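# Positivity of the CM line bundle for K-stable pairs with arbitrary polarization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the CM line bundle of a family of polarized pairs is pseudo-effective if the very general fibre is K-semistable, and big if that fibre is uniformly K-stable and the variation is maximal. The polarization is arbitrary, and nothing is assumed about the singularities of the special fibres. We also prove a torus-equivariant version and deduce nefness and ampleness.

## 1. Introduction

We work over $\mathbb C$. A *polarized family* $f:(X,D,L)\to T$ consists of a flat projective morphism of normal varieties with connected fibres of dimension $n\ge1$, an $f$-ample line bundle $L$, and an effective $\mathbb Q$-divisor $D$ such that
$$K:=K_{X/T}+D$$
is $\mathbb Q$-Cartier. For a general fibre $(Y,B,L_Y)$ put $V=L_Y^n$ and $\bar S=-n(K_Y+B)\cdot L_Y^{n-1}/V$. The *CM class* is
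$$\lambda=\frac1V f_*\Big(K\cdot L^n+\frac{\bar S}{n+1}L^{n+1}\Big).$$
It does not change if we replace $L$ by a positive multiple or add a pullback from $T$. When $L$ is a multiple of $-K$, it is a positive multiple of $-f_*(-K)^{n+1}$.

The family has *maximal variation* if, over some dense open subset of $T$, each isomorphism class of triples $(X_t,D_t,L_t)$ occurs only finitely often.

### Previous results

Odaka's K-moduli conjecture predicts that K-stability of the fibres makes $\lambda$ positive for every polarization (see [H1, §1.1]). The following cases were known.

* **Log Fano fibres.** Codogni and Patakfalvi [CP] proved semipositivity, and bigness when $D=0$. Posva [P] proved bigness for any $D$, assuming maximal variation, uniformly K-stable general fibres, and that every fibre is klt. Xu and Zhuang [XZ] extended this to reduced uniform K-stability. Together with [LXZ], this gives ampleness on log Fano K-moduli spaces.
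* **Canonically polarized fibres.** Patakfalvi and Xu [PX] proved ampleness.
* **Metric or GIT hypotheses.** Positivity holds for smooth families of cscK manifolds [FS, DN]. Semipositivity holds under asymptotic Hilbert semistability [FR].
* **Arbitrary polarizations.** The strongest algebraic results I know are Hattori's [H1, H2]. He proves bigness and ampleness for *specially K-stable* klt fibres. This means that $K_Y+B+\delta(Y,B,L_Y)L_Y$ is ample and that $(Y,L_Y)$ is uniformly J-stable with respect to this class.

### New results

We assume only K-stability in the usual sense of test configurations. Definitions are recalled in §2.

**Theorem A.** *Let $f:(X,D,L)\to T$ be a polarized family over a smooth projective variety.*

1. *If the very general fibre is K-semistable, then $\lambda$ is pseudo-effective.*
2. *If the very general fibre is uniformly K-stable and the variation is maximal, then $\lambda$ is big.*
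3. *More generally, let a torus $\mathbb T$ act on $(X,D,L)$ over $T$. If the very general fibre is $\mathbb T$-uniformly K-stable and the variation is maximal, then $\lambda$ is big.*

**Corollary B.** *Let $f$ be a polarized family over a normal proper variety $T$. Assume that all fibres are normal and that none is contained in $\operatorname{Supp}D$. Then the conclusions of Theorem A hold. Moreover:*

1. *If every fibre is K-semistable, then $\lambda$ is nef.*
2. *If every fibre is uniformly K-stable (or $\mathbb T$-uniformly K-stable, with $\mathbb T$ as above), and each isomorphism class of fibres occurs only finitely often, then $\lambda$ is ample.*

Theorem A removes both the Fano hypothesis and the klt hypothesis from Posva's theorem. The special fibres may be reducible or non-reduced, and the general fibre may be strictly log canonical.

It also replaces Hattori's special K-stability by uniform K-stability, which is strictly weaker. For example, let $Y=\mathbb P(E)$, where $E$ is a stable bundle of rank 2 and degree 0 on a curve of genus at least 2. Let $\ell$ be a fibre and $L_Y=\mathcal O(1)+2\ell$. This class contains a locally symmetric cscK metric and $\operatorname{Aut}^0(Y)$ is trivial, so $(Y,L_Y)$ is uniformly K-stable [BDL, BHJ2]. But the divisor $\ell$ shows that $\delta\le1$, so $(K_Y+\delta L_Y)\cdot\ell<0$.

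We do not treat non-normal fibres in Corollary B. In Theorem A(3) the torus must act on the whole family.

### Method

The main step is Theorem 4.1. From a family over a curve we construct test configurations of a fibre whose Mabuchi invariants are asymptotically at most $\deg\lambda$. We approximate the filtration that the family induces on the section ring of $L-tK$, and then return to $L$ by adding $t$ times the log canonical divisor. The minimal model program turns the result into a test configuration. Weak positivity bounds its volume, and the Khovanskii–Teissier inequality then bounds its Mabuchi invariant.

Filtrations induced by families, and torus twists of families, come from [CP, XZ]. Running the MMP on test configurations is due to Li and Xu [LX]. Related adjoint perturbations occur in [DZ]. Trusiani [Tr] controls the canonical term in Fujita approximations by a different method, which we do not use. Lemma 5.3 is a variant of Kollár's ampleness lemma [K].

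## 2. Preliminaries

### Invariants over a curve

Let $f:Z\to C$ be a fibration of a projective variety over a smooth projective curve of genus $g$. Fix $p\in C$, put $F=f^*p$, and let $Y$ be a general fibre. For an $f$-ample $\mathbb Q$-divisor $M$ put
$$e(M)=\frac{M^{n+1}}{(n+1)M_Y^n},\qquad \tau(M)=\sup\{s: M-sF\text{ is big}\},\qquad J(M)=\tau(M)-e(M).$$
The number $\tau(M)$ is also the pseudo-effective threshold.

Siu's inequality [Laz, Theorem 2.2.15] says that, for nef $P$ and $Q$, the class $P-Q$ is big if $P^{n+1}>(n+1)P^n\cdot Q$. It implies $J(M)\ge0$. For a polarized family over $C$, differentiation gives
$$\deg\lambda=\tfrac{d}{dt}\big|_{t=0}\,e(L+tK).\tag{2.1}$$

Suppose that a torus $\mathbb T$, possibly trivial, acts on $Z$ over $C$, and that $M$ is linearized. Torus actions are always assumed to have finite kernel and to preserve the boundary. We give $K$ its canonical linearization.

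Let $\Pi$ be the moment polytope of $(Y,M_Y)$, and let $\bar u=\bar u(M_Y)$ be the barycentre of its Duistermaat–Heckman measure. It is an interior point of $\Pi$. For a real cocharacter $\xi$ put
$$\tau_\xi(M)=\sup\Big\{\frac{w+\langle u,\xi\rangle}{m}: H^0(Z,mM-wF)_u\ne0\Big\},$$
$$J_\xi(M)=\tau_\xi(M)-e(M)-\langle\bar u,\xi\rangle,\qquad J_{\mathbb T}(M)=\inf_\xi J_\xi(M).$$
Here the subscript $u$ denotes a weight space. For the trivial torus, $J_{\mathbb T}=J$.

The function $\xi\mapsto J_\xi(M)$ is Lipschitz with constant $\operatorname{diam}\Pi$. If $H^0(Z,mM)\to H^0(Y,mM_Y)$ is onto for all sufficiently divisible $m$, then taking $w=0$ gives
$$J_\xi(M)\ge c_0|\xi|-e(M),\tag{2.2}$$
where $c_0>0$ depends only on $\Pi$ and $\bar u$.

### K-stability

Test configurations $(\mathcal Z,\mathcal P)\to\mathbb P^1$ of $(Y,B,L_Y)$ are normal, relatively ample, and compactified trivially at $\infty$. Let $\mathcal B$ be the closure of $B\times\mathbb G_m$. The non-Archimedean Mabuchi functional is
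$$\mathbf M(\mathcal P)=\frac1V\Big((K_{\mathcal Z/\mathbb P^1}+\mathcal B+\mathcal Z_{0,\rm red}-\mathcal Z_0)\cdot\mathcal P^n+\frac{\bar S}{n+1}\mathcal P^{n+1}\Big).$$
The invariant $J(\mathcal P)$ is the usual $J^{\rm NA}$, and $J_{\mathbb T}(\mathcal P)$ is the usual reduced $J$-norm [BHJ1, XZ].

A polarized lc pair is *K-semistable* if $\mathbf M\ge0$ on all test configurations. It is *$\mathbb T$-uniformly K-stable* if, for some $\gamma>0$, we have $\mathbf M\ge\gamma J_{\mathbb T}$ on all $\mathbb T$-equivariant test configurations. For trivial $\mathbb T$ this is *uniform K-stability*. For a maximal torus it is reduced uniform K-stability.

Using Donaldson–Futaki invariants gives the same notions [BHJ1, §8]. Log canonicity is automatic for normal K-semistable pairs, by Odaka's theorem [BHJ1, §9].

### Results we quote

**(WP) Weak positivity** ([DM, Theorem D], extending work of Viehweg, Campana and Fujino). Let $f':Z'\to C$ be a fibration with $Z'$ smooth and projective. Let $\Delta'$ be an snc $\mathbb Q$-divisor with coefficients in $[0,1]$. If $P$ is Cartier and $P\sim_{\mathbb Q}r(K_{Z'/C}+\Delta')$ for an integer $r\ge1$, then $f'_*\mathcal O(P)$ is nef.

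**(MM) Minimal models** [HX, Theorem 1.1]. Let a dlt $\mathbb Q$-pair be projective over a variety $U$. Suppose that it has a good minimal model over an open set $U^0\subset U$, and that all its lc centres meet the preimage of $U^0$. Then it has a good minimal model over $U$.

**(FA) Fujita approximation** [LM, Theorem 3.5]. Let $R_\bullet$ be a graded linear series on a $d$-dimensional projective variety, such that $R_m$ defines a birational map for $m\gg0$. Let $M_m$ be the moving part of $R_m$ on a resolution of its base ideal. Then $M_m^d/m^d\to\operatorname{vol}(R_\bullet)$.

**(BD) Duality** [BDPP]. A class on a smooth projective variety is pseudo-effective if and only if it has nonnegative degree on the general member of every covering family of curves.

## 3. An extension lemma

We write $A_{Y,B}$ for log discrepancy.

**Lemma 3.1.** *Let $f:(Z,D,L)\to C$ be a polarized family over a smooth projective curve, with lc general fibre. Let $r\ge1$ be an integer with $rK$ Cartier, and let $G$ be a Cartier divisor.*

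*(a) If $G$ is ample, then $f_*\mathcal O(rK+G)$ is nef.*

*(b) Suppose $|G|\neq\emptyset$, with base ideal $\mathfrak a$. The following holds for all but finitely many fibres $(Y,B)$. If $\sigma\in H^0(Y,(rK+G)|_Y)$ satisfies*
$$v(\sigma)+rA_{Y,B}(v)\ge v(\mathfrak a\mathcal O_Y)$$
*for every divisorial valuation $v$ on $Y$, then $\sigma$ extends to a section of $rK+G+2gF$.*

*Proof.* Let $\mu:Z'\to Z$ be a log resolution of $(Z,D)$, and also of $\mathfrak a$ in case (b). Write $K_{Z'}+D'=\mu^*(K_Z+D)$.

Write $\mu^*G\sim_{\mathbb Q}\Gamma+\Phi$ as follows. In (a), $\Phi=0$ and $\Gamma$ is general with coefficients at most 1. In (b), $\Phi$ is the fixed part of $\mu^*|G|$ and $\Gamma$ is a general member of the free part.

Obtain $\Delta'$ from the snc divisor $D'+(\Gamma+\Phi)/r$ by truncating its coefficients to $[0,1]$. Then
$$r(K_{Z'/C}+\Delta')\sim_{\mathbb Q}P:=\mu^*(rK+G)+E_+-E_-,$$
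where $E_\pm$ are effective integral divisors, $E_+$ is exceptional, and
$$\operatorname{ord}_EE_-=\max\{0,\ \operatorname{ord}_E\Phi-rA_{Z,D}(E)\}.$$
By (WP), $\mathcal W=(f\mu)_*\mathcal O(P)$ is a nef subsheaf of $f_*\mathcal O(rK+G)$.

In (a), $E_-$ is vertical because the general fibre is lc. So $\mathcal W$ has full rank, and $f_*\mathcal O(rK+G)$ is nef.

In (b), let $Y'=\mu^{-1}(Y)$ be a general fibre. The hypothesis implies that $\mu^*\sigma$ vanishes along $E_-|_{Y'}$. By generic base change, $\sigma$ lies in the corresponding fibre of $\mathcal W$. Since $\mathcal W$ is nef, Serre duality gives $H^1(\mathcal W(2gp-x))=0$ for all $x\in C$. Hence $\mathcal W(2gp)$ is globally generated, and $\sigma$ extends. ∎

## 4. From a family to test configurations

**Theorem 4.1.** *Let $f:(Z,D,L)\to C$ be a polarized family over a smooth projective curve, with lc general fibre and an action of a possibly trivial torus $\mathbb T$. All but countably many fibres $(Y,B,L_Y)$ admit $\mathbb T$-equivariant test configurations $(\mathcal Z_j,\mathcal P_j)$ with*
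$$\limsup_j\mathbf M(\mathcal P_j)\le\deg\lambda,\qquad \liminf_jJ_{\mathbb T}(\mathcal P_j)\ge J_{\mathbb T}(L).$$
*In particular, if $\gamma\ge0$ and uncountably many fibres satisfy $\mathbf M\ge\gamma J_{\mathbb T}$, then*
$$\deg\lambda\ge\gamma J_{\mathbb T}(L).\tag{4.1}$$

*Proof.* Adding a multiple of $F$, we may assume that $L$ is ample. Fix a positive integer $a$ with $aL\pm K$ ample. For an integer $j>a$ put
$$t=1/j,\qquad\theta=1-at,\qquad L_t=L-tK=\theta L+t(aL-K).$$
The divisor $L_t$ is ample.

Choose one nonzero section in each nonzero space $H^0(Z,mL-wF)_u$ with $m\ge1$ and $w\ge0$. Enumerate these as $s_1,s_2,\dots$. Since $L$ is ample, the corresponding triples $(m,w,u)$ suffice to compute every $\tau_\xi(L)$. Also fix nonzero eigensections $s_\pm$ of multiples of $aL\pm K$.

After discarding countably many fibres, we may assume that $Y$ is general, that none of these sections vanishes identically on $Y$, and that Lemma 3.1(b) holds on $Y$ for all admissible pairs $(r,G)=(kt,\,kL_t-wF)$ with $j,k,w$ integers.

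**Step 1: a linear series on $Y\times\mathbb P^1$.** Let $z$ be the coordinate on $\mathbb P^1$. For an ample $\mathbb Q$-divisor $M$ on $Z$ and divisible $m$, put
$$R_{m,w}(M)=\operatorname{Im}\big(H^0(Z,mM-wF)\to H^0(Y,mM_Y)\big),\qquad R_m(M)=\bigoplus_{w\ge0}R_{m,w}(M)z^{-w}.$$
Since $R_{m,w}(M)=0$ for $w>m\tau(M)$, this is a graded linear series on $Y\times\mathbb P^1$.

If we used $Y$ in place of $F$, the dimensions of the images would sum to $h^0(Z,mM)$. Line bundles of degree $2g$ on $C$ are base point free, so each of these two filtrations is contained in the other after shifting $w$ by $2g$. Therefore
$$\dim R_m(M)=h^0(Z,mM)+O(m^n).\tag{4.2}$$

For large divisible $m$ we have $R_{m,0}(M)=R_{m,1}(M)=H^0(Y,mM_Y)$. Thus $R_m(M)$ is birational, and is base point free away from $Y_0=Y\times\{0\}$.

Now take $M=L_t$, and take $m$ sufficiently large and divisible, depending on $j$. Let
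$$\rho:\mathcal Y\to Y\times\mathbb P^1$$
be a $\mathbb T\times\mathbb G_m$-equivariant log resolution of $B\times\mathbb P^1+Y_0$ and of the base ideal of $R_m(L_t)$. Choose it to be a product away from $0$. Let $m\mathcal A$ be the moving part of $R_m(L_t)$. Then $\mathcal A$ is semiample. By (FA) and (4.2) we can arrange that
$$(\mathcal A^{n+1})^{1/(n+1)}\ge(L_t^{n+1})^{1/(n+1)}-t^2.\tag{4.3}$$
We also write $\rho^*$ for pullback from $Y$. Since $R_{m,0}(L_t)$ is base point free,
$$\mathcal A=\rho^*(L_t|_Y)+\mathcal E_1,$$
with $\mathcal E_1\ge0$ supported on $\mathcal Y_0$.

**Step 2: the test configuration.** Let $\Delta$ be the strict transform of $B\times\mathbb P^1+Y_0$ plus the reduced exceptional divisor. Because $(Y\times\mathbb P^1,B\times\mathbb P^1+Y_0)$ is lc,
$$\mathcal K:=K_{\mathcal Y/\mathbb P^1}+\Delta-\mathcal Y_0=\rho^*(K_Y+B)+\mathcal E_2$$
with $\mathcal E_2\ge0$ exceptional. Put
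$$\mathcal L=\mathcal A+t\mathcal K=\rho^*L_Y+\mathcal E_1+t\mathcal E_2.$$
Since $L-\theta L_t=t(aL+\theta K)$, we also have
$$\mathcal L=\theta\mathcal A+t\rho^*\big((aL+\theta K)|_Y\big)+(1-\theta)\mathcal E_1+t\mathcal E_2,\tag{4.4}$$
and $aL+\theta K=\theta(aL+K)+(1-\theta)aL$ is ample.

Choose a general $\Theta\sim_{\mathbb Q}\mathcal A/t$ with small coefficients, and a small rational $\eta>0$. The pair $(\mathcal Y,\Delta-\eta\mathcal Y_0+\Theta)$ is dlt and has no lc centre inside $\mathcal Y_0$. Its log canonical divisor is $\mathbb Q$-linearly equivalent to $\mathcal L/t$ over $\mathbb P^1$.

Over $\mathbb P^1\setminus0$ this divisor is $\rho^*L_Y/t+\mathcal E_2$. An MMP with scaling over $Y\times(\mathbb P^1\setminus0)$ terminates and contracts the effective exceptional divisor $\mathcal E_2$ [Bi, Theorem 1.8]. This gives a good minimal model over $\mathbb P^1\setminus0$. By (MM), there is one over $\mathbb P^1$.

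Hence $\mathcal L$ has a relative ample model $(\mathcal Z,\mathcal P)=(\mathcal Z_j,\mathcal P_j)$. It is the Proj of the relative section algebra of $\mathcal L$. So it is normal and equivariant, and it equals $(Y,L_Y)\times(\mathbb P^1\setminus0)$ away from $0$. It is therefore a test configuration.

The map $\mathcal Y\dashrightarrow\mathcal Z$ is a birational contraction. On a common resolution, $\mathcal L-\mathcal P$ is effective and exceptional over $\mathcal Z$. The pushforward of $\mathcal K$ is $K_{\mathcal Z/\mathbb P^1}+\mathcal B+\mathcal Z_{0,\rm red}-\mathcal Z_0$. Computing on the resolution, we get
$$\mathcal L\cdot\mathcal P^n=\mathcal P^{n+1},\qquad V\,\mathbf M(\mathcal P)=\mathcal K\cdot\mathcal P^n+\tfrac{\bar S}{n+1}\mathcal P^{n+1}.\tag{4.5}$$

Since $\mathcal L-\rho^*L_Y$ is effective, the direct image of $k\mathcal P$ on $\mathbb P^1$ is generically globally generated for divisible $k$. A vector bundle on $\mathbb P^1$ with this property is globally generated. Thus $\mathcal P$ is nef, and (4.4) gives
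$$\mathcal P^{n+1}=\operatorname{vol}(\mathcal L)\ge\theta^{n+1}\mathcal A^{n+1}.\tag{4.6}$$

**Step 3: the bound $\mathcal P^{n+1}\le L^{n+1}$.** Let $q$ be the largest $i$ with $R_{m,i}(L_t)\ne0$. Let $k=k'm$ be sufficiently divisible. The space $H^0(\mathcal Y,k\mathcal L)$ is spanned by sections $\sigma z^{-w}$ with $\sigma\in H^0(Y,kL_Y)$ and $w\ge0$. We claim that for such a section
$$\sigma\in R_{k,\,w-q^2-2g}(L)\qquad\text{whenever }w\ge q^2+2g.\tag{4.7}$$

Assume $\sigma\neq0$, and let $v$ be a divisorial valuation on $Y$. Put
$$x=v(\sigma)+ktA_{Y,B}(v),\qquad a_i=\min\{v(s):s\in R_{m,i}(L_t)\}\quad(0\le i\le q).$$
Then $a_0=0$ and all $a_i\ge0$.

For rational $c>0$, consider the valuation $v_c(\sum h_iz^i)=\min_i(v(h_i)+ci)$. Its log discrepancy for $(Y\times\mathbb P^1,B\times\mathbb P^1+Y_0)$ is $A_{Y,B}(v)$. Hence
$$v_c(\mathcal E_2)=A_{Y,B}(v)-A_{\mathcal Y,\Delta}(v_c)\le A_{Y,B}(v).$$
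By the definition of $\mathcal A$, we have $v_c(m\mathcal E_1)=\max_i(ci-a_i)$. Since $\sigma z^{-w}$ is a regular section of $k\mathcal L$, it follows that
$$x\ge\min_i\big(k'a_i+c(w-k'i)\big).$$
By continuity this holds for all real $c\ge0$. Linear programming duality now gives real numbers $y_0,\dots,y_q\ge0$ with
$$\sum y_i=k',\qquad\sum iy_i\ge w,\qquad\sum a_iy_i\le x.$$

For each $i\ge1$, take $\lfloor y_i\rfloor$ copies of a section attaining $a_i$. Complete these to $k'$ factors using a section attaining $a_0=0$. The product lies in $R_{k,w-q^2}(L_t)$ and has valuation at most $x$.

Thus the base ideal $\mathfrak a$ of $|kL_t-(w-q^2)F|$ satisfies
$$v(\mathfrak a\mathcal O_Y)\le v(\sigma)+ktA_{Y,B}(v)$$
for every $v$. Since $ktK+kL_t=kL$, Lemma 3.1(b) with $r=kt$ proves (4.7).

Summing (4.7) over $w$ and using (4.2), we get
$$h^0(\mathcal Y,k\mathcal L)\le\dim R_k(L)+(q^2+2g)h^0(Y,kL_Y)=h^0(Z,kL)+O(k^n).$$
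As $q$ is independent of $k$, this gives $\mathcal P^{n+1}\le L^{n+1}$.

**Step 4: the Mabuchi invariant.** Let $\alpha_j$, $\beta_j$, $\beta$ be the $(n+1)$-st roots of $\mathcal A^{n+1}$, $\mathcal P_j^{n+1}$, $L^{n+1}$ respectively. By (4.3), (4.6) and Step 3,
$$\alpha_j\ge\beta-t\,\frac{K\cdot L^n}{\beta^n}-O(t^2),\qquad\theta\alpha_j\le\beta_j\le\beta.$$
In particular $\beta_j\to\beta$.

Both $\mathcal A$ and $\mathcal P_j$ are nef, so the Khovanskii–Teissier inequality gives $\mathcal A\cdot\mathcal P_j^n\ge\alpha_j\beta_j^n$. By (4.5),
$$t\,\mathcal K\cdot\mathcal P_j^n=\mathcal P_j^{n+1}-\mathcal A\cdot\mathcal P_j^n\le\beta_j^n(\beta-\alpha_j)\le t\Big(\frac{\beta_j}{\beta}\Big)^nK\cdot L^n+O(t^2).$$
Divide by $t$ and use (4.5) again. This gives $\limsup\mathbf M(\mathcal P_j)\le\deg\lambda$.

**Step 5: the norm.** Consider one of the chosen sections $s_i\in H^0(Z,m_iL-w_iF)_{u_i}$ with $i\le j$. In Step 1 we may take $m$ divisible enough for the following construction to work for these finitely many $i$.

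Because $L_t=\theta L+t(aL-K)$, multiplying $s_i^{\theta m/m_i}$ by a power of $s_-$ gives a nonzero element of $R_{m,w}(L_t)$ with $w=\theta mw_i/m_i$. The corresponding section of $m\mathcal A$ vanishes to order $w$ along $\mathcal Y_\infty$.

Now use (4.4). Multiply a power of this section by powers of $s_+|_Y$ and of a fixed eigensection of a multiple of $L_Y$, to obtain a section of a multiple of $\mathcal L$. The auxiliary factors contribute $O(t)$ to the normalized $\mathbb T$-weight. Therefore
$$\tau_\xi(\mathcal P_j)\ge\theta^2\,\frac{w_i+\langle u_i,\xi\rangle}{m_i}-O(t|\xi|).$$
Since $e(\mathcal P_j)\to e(L)$, we obtain $\liminf_jJ_\xi(\mathcal P_j)\ge J_\xi(L)$ for every $\xi$.

The functions $\xi\mapsto J_\xi(\mathcal P_j)$ are uniformly Lipschitz. By (2.2), they attain their minima in a fixed compact set. Hence $\liminf_jJ_{\mathbb T}(\mathcal P_j)\ge J_{\mathbb T}(L)$. ∎

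## 5. Three estimates

To prove bigness we need estimates that are uniform over all curves through a very general point of $T$. We write $\mathbb P(W)$ for the bundle of rank one quotients, and $\mu_{\min}$ for the minimal Harder–Narasimhan slope.

The first estimate says that a small $J$-norm forces approximate nefness.

**Lemma 5.1.** *Let $(Z,D,L)\to C$ be a polarized family over a smooth projective curve. Suppose $L$ is the pullback of $\mathcal O(1)$ under a finite $C$-morphism $Z\to\mathbb P(W)$ that is birational onto its image. Put $b=e(L)-\mu_{\min}(W)$. For rational $0<\epsilon<1$, set*
$$\nu=V\big(2\epsilon b+\epsilon^{-n}J(L)\big).$$
*Then $L-(e(L)-\nu)F$ is nef.*

*Proof.* Put $L_0=L-e(L)F$, so that $L_0^{n+1}=0$ and $\tau(L_0)=J(L)$. The class $L_0+bF$ is nef, so $b\ge0$.

Replace $Z$ by its image; normality will not be used. Let $\Sigma$ be a curve with $h:=L_0\cdot\Sigma<0$. It is horizontal. A finite base change multiplies $e$, $b$ and $J$ by its degree. After base change to the normalization of $\Sigma$, we may therefore assume that $\Sigma$ is a section. Then $h\ge-b$, and we must show $-h\le\nu$.

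Let $W'=\ker(W\to L|_\Sigma)$. It is a quotient of $\wedge^2W\otimes(L|_\Sigma)^{-1}$, so
$$\mu_{\min}(W')\ge2(e(L)-b)-(e(L)+h)\ge e(L)-2b.$$
Blow up $\Sigma$, with exceptional Cartier divisor $E$. The pullback of $W'$ surjects onto $L-E$. Hence $L_0+2bF-E$ is nef, and $L_0-\epsilon E$ is ample over $C$.

Let $\kappa\ge1$ be the multiplicity of $Z$ along $\Sigma$. For any class $P$ on $Z$ and any $x$,
$$(P-xE)^{n+1}=P^{n+1}-(n+1)x^n\kappa\,P\cdot\Sigma+x^{n+1}(-E)^{n+1}.$$
Taking $P=L_0+2bF$ and $x=1$ gives $(-E)^{n+1}\ge-2(n+1)bV$. Taking $P=L_0$ and $x=\epsilon$ then gives
$$(L_0-\epsilon E)^{n+1}\ge(n+1)\epsilon^n(-h-2\epsilon bV).$$
On the other hand, $e(L_0-\epsilon E)\le\tau(L_0-\epsilon E)\le J(L)$. The fibre degree of $L_0-\epsilon E$ is at most $V$, so $(L_0-\epsilon E)^{n+1}\le(n+1)VJ(L)$. Comparing the two bounds gives $-h\le\nu$. ∎

**Lemma 5.2.** *Let $(Z,D,L)\to C$ be a polarized family over a smooth projective curve, with lc general fibre and $L$ ample. Let $0<t\le1/(n+1)$ be rational, and suppose $N=L+tK$ is $f$-ample. Then $N$ is nef and*
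$$N^{n+1}+N^n\cdot D\le c\,\big(e(L)+|\deg\lambda|\big),$$
*where $c$ depends only on $n,t,V,\bar S$.*

*Proof.* For divisible $k$, the bundle $f_*\mathcal O(kN)$ is nef by Lemma 3.1(a), and it generates $kN$. So $N$ is nef. We have
$$L^n\cdot N=V\big((n+1-t\bar S)e(L)+t\deg\lambda\big).\tag{5.1}$$

Put $a=2nL_Y^{n-1}\cdot N_Y/V=2(n-t\bar S)>0$. Take $x>2L^n\cdot N/V$ and put $P=aL+xF$. Then
$$P^n\cdot N=a^nL^n\cdot N+\tfrac12a^nxV<a^nxV\le\frac{P^{n+1}}{n+1}.$$
By Siu's inequality $P-N$ is big. Hence
$$N^{n+1}\le P^{n+1}=(n+1)Va^n\big(a\,e(L)+x\big).$$
Letting $x$ decrease to $2L^n\cdot N/V$ and using (5.1) gives the required bound for $N^{n+1}$.

Let $\mu:Z'\to Z$ be a resolution, with general fibre $Y'$. By Kawamata–Viehweg vanishing, $h^0(K_{Y'}+i\mu^*L)$ is a polynomial of degree $n$ in $i\ge1$. It is therefore nonzero for some $1\le i\le n+1$. For this $i$, the direct image of $K_{Z'/C}+i\mu^*L$ is nonzero, and it is nef by (WP). So this divisor is pseudo-effective. As $1/t\ge i$,
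$$t\,N^n\cdot D=N^{n+1}-t\,N^n\cdot(K_{Z/C}+L/t)\le N^{n+1}.\qquad∎$$

The last estimate is where maximal variation enters. It applies to any model of the family over a curve, which will allow us to twist.

**Lemma 5.3.** *Let $(X,D,M)\to T$ be a polarized family of maximal variation, with $T$ smooth projective and $M$ relatively very ample. Let $H$ be a very ample divisor on $T$. There are a dense open set $U\subset T$ and a constant $c$ with the following property.*

*Let $C\to T$ be a morphism from a smooth projective curve whose image meets $U$. Let $f:(Z,D_Z,M_Z)\to C$ be a polarized family that agrees with the pullback family over a dense open subset of $C$. If $M_Z$ is relatively globally generated and $W=f_*M_Z$ is nef, then*
$$H\cdot C\le c\,\big(M_Z^{n+1}+M_Z^n\cdot D_Z+1\big).$$

*Proof.* Fix $d\geq1$ with $dD$ integral. Choose $U$ over which the fibres are normal and not contained in $\operatorname{Supp}D$, the isomorphism classes are finite, and the direct image of $M$ is free of rank $w$ and commutes with base change.

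A basis of $H^0(X_t,M_t)$ embeds $X_t$ in $\mathbb P^{w-1}$. The Chow forms of $X_t$ and of $dD_t$ define a morphism
$$\chi:U\times\mathrm{PGL}_w\to\mathbb P^{a}\times\mathbb P^{a'}.$$
Omit the second factor if $D_t=0$. Each fibre of $\chi$ has finite image in $U$.

Choose a smooth projective compactification $Q$ of $U\times\mathrm{PGL}_w$ on which both $\chi$ and the projection $\pi$ to $T$ extend. Take $H$ effective. Each component of a general fibre of $Q\to\chi(Q)$ is contracted by $\pi$ and is not contained in $\pi^{-1}(H)$. It is therefore disjoint from $\pi^{-1}(H)$. So $\chi(\pi^{-1}H)$ is a proper closed subset of $\chi(Q)$, and for some $c_1>0$,
$$c_1\chi^*\mathcal O(1,1)-\pi^*H\sim R\ge0.\tag{5.2}$$
Shrink $U$ so that $R$ contains no $\{t\}\times\mathrm{PGL}_w$ with $t\in U$.

Now let $Z\to C$ be as in the statement. Let $\mathbb S\to C$ be the bundle of lines in $W^{\oplus w}$. It is birational to $C\times\mathrm{PGL}_w$. Since $W$ is nef, all slopes of the symmetric powers of $(W^\vee)^{\oplus w}$ are at most $0$. Hence $\mathcal O_{\mathbb S}(1)-F$ is not pseudo-effective.

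By (BD), there is a smooth curve $C'\to\mathbb S$ through a general point, of some degree $d'$ over $C$, such that $\ell=\mathcal O_{\mathbb S}(-1)|_{C'}$ has degree greater than $-d'$. Relative ampleness of $\mathcal O_{\mathbb S}(1)$ forces $d'>0$. The tautological map $\ell^{\oplus w}\to W|_{C'}$ is generically an isomorphism. It induces a morphism $C'\to Q$ whose image is not contained in $R$.

It remains to bound the degrees of the Chow forms along $C'$. Let $S$ be an effective horizontal cycle on $Z$, of relative dimension $r$ and fibre degree $\delta$. Consider the $(r+1)$-fold fibre product of the bundle of lines in $W$, with tautological classes $h_0,\dots,h_r$. The tuples of sections having a common zero on $S$ form an effective divisor. Its class is the pushforward of $S\cdot\prod_i(M_Z+h_i)$, namely
$$\delta\sum_i h_i+\Lambda,\qquad\Lambda\in\operatorname{Pic}(C),\quad\deg\Lambda=M_Z^{r+1}\cdot S.$$
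Its equation is a map $(\operatorname{Sym}^\delta W)^{\otimes(r+1)}\to\Lambda$, which is the Chow form on a general fibre.

So along $C'$ the Chow coordinates of $S$ are sections of $\Lambda|_{C'}\otimes\ell^{-\delta(r+1)}$. This bundle has degree at most $d'(M_Z^{r+1}\cdot S+\delta(r+1))$.

Apply this to $Z$ and to the horizontal part of $dD_Z$. The vertical part contributes nonnegatively to $M_Z^n\cdot D_Z$, because $M_Z$ is nef. Intersecting (5.2) with $C'$ and dividing by $d'$ proves the lemma. ∎

## 6. Proofs of the main results

### Restriction to curves

Let $f$ be as in Theorem A, with $\dim T\ge1$. Take $\mathbb T$ trivial in parts (1) and (2).

All the data are defined over a countable algebraically closed field $k_0\subset\mathbb C$. The fibres over $k_0$-generic points of $T(\mathbb C)$ are conjugate under $\operatorname{Aut}(\mathbb C/k_0)$. So they all satisfy $\mathbf M\ge\gamma J_{\mathbb T}$ with the same $\gamma$. Here $\gamma=0$ in part (1), and $\gamma>0$ in parts (2) and (3).

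Call a nonconstant morphism $C\to T$ from a smooth projective curve *good* if its image contains a $k_0$-generic point. Then all but countably many points of $C$ map to such points. By (BD), pseudo-effectivity can be tested on good curves.

For good $C$, the scheme $X_C=X\times_TC$ is flat over $C$ with normal integral generic fibre, so it is integral. Let $Z$ be its normalization. Define $D_Z$ by
$$K_{Z/C}+D_Z=K|_Z,$$
using the natural identification over the generic point of $C$.

We check that $D_Z\ge0$. This is clear for horizontal components. At the generic points of every fibre, the flat morphism $f$ is Cohen–Macaulay, so $\omega_{X/T}$ commutes with base change there. For $rK$ Cartier, we thus get a map $\omega_{X_C/C}^{\otimes r}\to\mathcal O(rK)|_{X_C}$ near these points. Over such a point the semilocal ring of $Z$ is a principal ideal domain, so $\omega_{Z/C}$ has a generator $\omega$ there. The trace map sends $\omega$ into $\omega_{X_C/C}$. Hence $\omega^{\otimes r}$ is a regular section of $\mathcal O(rK)|_Z$. This says that the vertical coefficients of $D_Z$ are nonnegative.

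So $(Z,D_Z,L_Z)\to C$ is a polarized family. By the projection formula its CM degree is $\lambda\cdot C$. Now (4.1) gives
$$\lambda\cdot C\ge\gamma J_{\mathbb T}(L_Z).\tag{6.1}$$
With $\gamma=0$, this proves **Theorem A(1)**. In the other two cases the fibres satisfy $\mathbf M\ge0$ on equivariant test configurations, so again $\lambda\cdot C\ge0$.

### Twisting

This subsection is needed only when $\mathbb T$ is nontrivial. Let $\xi$ be an integral cocharacter and $z$ a local parameter at $p\in C$. Following [XZ], reglue the restrictions of $Z$ to $C\setminus p$ and to a neighbourhood of $p$ by the automorphism $\xi(z)$. This gives a polarized family $(Z_\xi,D_\xi,L_\xi)$ which is isomorphic to the original one locally over $C$.

Every linearized $f$-ample $M$ has a twist $M_\xi$. With the appropriate sign convention,
$$f_*(mM_\xi)=\bigoplus_u(f_*(mM))_u\otimes\mathcal O_C(\langle u,\xi\rangle p).$$
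By Riemann–Roch, $e(M)$ is the limit of the slope of $f_*(mM)$ divided by $m$. Hence
$$e(M_\xi)=e(M)+\langle\bar u(M_Y),\xi\rangle,\qquad J(M_\xi)=J_\xi(M).$$

The twist of $K$ is $K_{Z_\xi/C}+D_\xi$. By (2.1), twisting therefore changes the CM degree by a linear function of $\xi$ that depends only on the fibre. Applying the same computation to $Y\times\mathbb P^1$ identifies this function with $\mathbf M$ on product test configurations. It is nonnegative at both $\xi$ and $-\xi$, so it vanishes. Thus $Z_\xi$ also has CM degree $\lambda\cdot C$.

### Proof of Theorem A(2) and (3)

Maximal variation is preserved when $L$ is replaced by a relatively ample line bundle $kL+rK$, with $k>0$ and $rK$ Cartier. Indeed, isomorphisms of pairs preserve $r(K_Y+B)$, and the $k$-torsion subgroup of $\operatorname{Pic}(Y)$ is finite. So each new isomorphism class is a finite union of old ones.

Replacing $L$ by a multiple plus a pullback from $T$, we may therefore assume that $L$ is very ample on $X$. Fix a rational $0<t\le1/(n+1)$ and a positive integer $k$ such that $kt$ is an integer, $ktK$ is Cartier, and $M=k(L+tK)$ is $f$-very ample. Fix a very ample $H$ on $T$, and let $U$ be given by Lemma 5.3 for $M$.

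Let $C$ be a good curve meeting $U$, and put
$$h=H\cdot C,\qquad l=\lambda\cdot C+1\ge1.$$
Below, $\lesssim$ means inequality up to a positive factor independent of $C$ and of $\epsilon$.

Since $f_*L^{n+1}$ is a fixed class on $T$, we have $e(L_Z)\lesssim h$. By (6.1) and the Lipschitz property, there is an integral cocharacter $\xi$ with
$$J(L_\xi)=J_\xi(L_Z)\lesssim l.$$
By (2.2), $|\xi|\lesssim h+l$. When $\mathbb T$ is trivial, simply take $\xi=0$.

The bundle
$$W=\bigoplus_uH^0(X,L)_u\otimes\mathcal O_C(\langle u,\xi\rangle p)$$
defines a finite morphism $Z_\xi\to\mathbb P(W)$. It is birational onto its image and pulls $\mathcal O(1)$ back to $L_\xi$. Moreover,
$$e(L_\xi)-\mu_{\min}(W)\lesssim e(L_Z)+|\xi|\lesssim h+l.$$

Let $0<\epsilon<1$ be rational, and let $\nu$ be given by Lemma 5.1. Let $s$ be the largest integer strictly below $e(L_\xi)-\nu$. Then $\bar L=L_\xi-sF$ is ample, because it is relatively ample and is the sum of a nef class and a positive multiple of $F$. Also
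$$e(\bar L)\le\nu+1\lesssim\epsilon h+\epsilon^{-n}l.$$

Put $N=\bar L+t(K_{Z_\xi/C}+D_\xi)$. The line bundle $kN$ is relatively globally generated. Its direct image is nef by Lemma 3.1(a). Over a dense open subset of $C$ it agrees with the pullback of $M$. Lemmas 5.3 and 5.2 now give
$$h\lesssim N^{n+1}+N^n\cdot D_\xi+1\lesssim e(\bar L)+l\lesssim\epsilon h+\epsilon^{-n}l.$$

Fix $\epsilon$ small enough to absorb the first term on the right. We obtain a constant $c>0$ such that
$$H\cdot C\le c\,(\lambda\cdot C+1)$$
for every good curve meeting $U$. Applying this to covers of $C$ of arbitrarily large degree removes the constant term. By (BD), $c\lambda-H$ is pseudo-effective. Hence $\lambda$ is big. ∎

### Proof of Corollary B

Under these hypotheses, the pullback of the family to any normal variety is again a polarized family. The class $\lambda$ is $\mathbb Q$-Cartier and commutes with such pullbacks [CP, §§2.4 and 3]. The conclusions of Theorem A follow by passing to a smooth projective birational model of $T$.

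If every fibre is K-semistable, or $\mathbb T$-uniformly K-stable, apply (4.1) with $\gamma=0$ over the normalization of each curve in $T$. This shows that $\lambda$ is nef.

For (2), let $S\subset T$ be a positive-dimensional subvariety, and let $S'\to S$ be a smooth projective birational model. The family over $S'$ has maximal variation. By Theorem A, $\lambda|_{S'}$ is big. It is also nef, so $\lambda^{\dim S}\cdot S>0$. The Nakai–Moishezon criterion shows that $\lambda$ is ample. ∎
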